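\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ep}{\epsilon}
\newcommand{\sg}{\sigma}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\numberwithin{equation}{section}

\title{Classification and universality of the $k$-tacnode processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The $k$-tacnode process describes two packets of nonintersecting Brownian paths that touch while $k$ paths pass from one packet to the other. Buckingham and Liechty found it in an exactly solvable model on the circle. We prove that it is universal and is determined by its shape. We classify all Brownian Gibbs line ensembles indexed by $\Z$ that contain one curve asymptotic to an upward parabola and one asymptotic to a downward parabola. If no curve has a finite asymptotic slope, the ensemble is a mixture of $k$-tacnode ensembles, of which there is exactly one for each integer $k$ and each pair of parabolas. Otherwise the only further parameters are finitely many slopes. When two packets with Tracy--Widom edges touch, on the line or on the circle, every bounded change of their boundary data leads to these limits. The Painlev\'e-II functions that govern winding numbers are shown to be universal as well. The proofs combine monotonicity, log-concavity, and total positivity with the Aggarwal--Huang characterization of the Airy line ensemble.
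\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Large systems of nonintersecting paths have a short list of local limits. The sine process appears in the bulk, the Airy line ensemble at a smooth edge \cite{PS,CH}, its deformations with wanderers when a few paths leave the edge \cite{AFvM10}, and the Pearcey process at a cusp \cite{TW06}. The sine, Airy, and Pearcey limits were first computed in solvable examples. They have since been established for general boundary data, for instance in lozenge tilings \cite{Agg,AHedge,HYZ}. This paper concerns the \emph{tacnode}, where two packets of paths touch and move apart again.

Adler, Ferrari, and van Moerbeke \cite{AFvM13} discovered the tacnode process for random walks. Delvaux, Kuijlaars, and Zhang \cite{DKZ} and Johansson \cite{Joh} obtained it for two packets of Brownian bridges, and Ferrari and Vet\H o \cite{FV} computed the extended kernel for unequal packets. It was found in domino tilings by Adler, Johansson, and van Moerbeke \cite{AJvM}, and by Liechty and Wang \cite{LW} for bridges on the circle, where a packet touches itself. Buckingham and Liechty \cite{BL} then showed that it is one member of a family. By adding a drift on the circle \cite{BLdrift} they forced $k$ paths through the point of contact, and they obtained a new kernel for each $k$. Their Riemann--Hilbert analysis requires all paths to start and end at one point, and we know of no other model that has been shown to produce their process for $k\ne0$. This leaves two questions. Is the $k$-tacnode process universal? Is the integer $k$ the only hidden parameter of a tacnode?

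We answer both questions by treating the limit as a Gibbs measure. The difficulty lies in the case $k\ne0$. For $k=0$ one can condition two Airy line ensembles on the event that they do not meet, which has positive probability. In contrast, without drift the probability that $k$ of $n$ paths cross is of order $n^{-k^2/3}$ \cite{BL}. In the limit each crossing path interacts with one packet for an infinite time, and then with the other.

To be precise, a \emph{line ensemble} is a sequence $L=(L_j)$ of random continuous functions on $\R$, indexed by $\Z$ or by $\N=\{1,2,\dots\}$, with $L_j>L_{j+1}$. A \emph{block} is a finite family of independent standard Brownian bridges on a common interval, with given strictly ordered endpoints, conditioned to avoid each other and to stay between two given continuous functions. These are its \emph{floor} and \emph{ceiling}, and either may be absent. Following Corwin and Hammond \cite{CH}, we call $L$ a \emph{Gibbs ensemble} if the following holds for all $i\le j$ and $s<t$. Given $L$ outside $\{i,\dots,j\}\times(s,t)$, the curves $L_i,\dots,L_j$ on $[s,t]$ form the block with floor $L_{j+1}$ and ceiling $L_{i-1}$.

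\subsection{Results on line ensembles}

We begin with what is known at an edge. Let $\mathcal A=(\mathcal A_j)_{j\ge1}$ be the stationary Airy line ensemble. Each $\mathcal A_1(t)$ has the law of a GUE Tracy--Widom variable $\chi$. For a quadratic polynomial $p$ with $p''=-q<0$, set
\begin{equation}\label{airy}
A^p_j(t):=p(t)+(2q)^{-1/3}\mathcal A_j\big((q^2/2)^{1/3}t\big),\qquad \gamma_j(q):=\frac12\left(\frac{9\pi^2j^2}{q}\right)^{1/3}.
\end{equation}
Then $A^p$ is a Gibbs ensemble \cite{CH}, and $A^p_j(t)+\gamma_j(q)\to p(t)$ as $j\to\infty$.

\begin{prop}[Characterization of the Airy line ensemble \cite{AH}]\label{prop-AH}
Let $Y$ be a Gibbs ensemble indexed by $\N$ and let $q>0$. Suppose that for each $\ep>0$ there is $K$ with $\Prob(|Y_1(t)+qt^2/2|\le\ep t^2+K)\ge1-\ep$ for every $t\in\R$. Then $Y$ has the law of $A^p$ with $p(t)=-qt^2/2+\alpha t+\beta$, where $(\alpha,\beta)$ is random and independent of $\mathcal A$.
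\end{prop}

This is stated in \cite{AH} for $q=\sqrt2$, and the general case follows by Brownian scaling.

Call a Gibbs ensemble indexed by $\Z$ \emph{parabolic} if almost surely there are indices $i,j$ and numbers $q_\pm>0$, all possibly random, such that
\begin{equation}\label{parabolic}
\frac{L_i(t)}{t^2}\to\frac{q_+}{2}\quad\text{and}\quad\frac{L_j(t)}{t^2}\to-\frac{q_-}{2}\qquad\text{as }|t|\to\infty.
\end{equation}
Nothing is assumed about the other curves.

By \emph{data} we mean a tuple $D=(p_+,p_-,\sg^-,\sg^+)$ of the following kind. The $p_\pm$ are quadratic polynomials with $p_\pm''=\pm q_\pm$ and $q_\pm>0$. The $\sg^\pm=(\sg_j^\pm)_{j\in\Z}$ are nonincreasing sequences in $[-\infty,\infty]$, equal to $+\infty$ for all sufficiently negative $j$ and to $-\infty$ for all sufficiently positive $j$. An ensemble \emph{has data $D$} if, almost surely,
\begin{equation}\label{data}
\lim_{t\to\pm\infty}\frac{L_j(t)}{|t|}=\sg_j^\pm,\qquad
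\lim_{j\to\infty}\big(L_{-j}(t)-\gamma_j(q_+)\big)=p_+(t),\qquad
\lim_{j\to\infty}\big(L_j(t)+\gamma_j(q_-)\big)=p_-(t),
\end{equation}
for each $j$ in the first limit and each $t$ in the others. A curve with a finite slope $\sg_j^\pm$ is a \emph{wanderer}. If there are no wanderers, then after a shift of the index there is a unique $k\in\Z$ such that
\begin{equation}\label{charge}
\sg_j^-=+\infty\iff j\le0,\qquad \sg_j^+=+\infty\iff j\le k.
\end{equation}
For $k>0$, the curves $L_1,\dots,L_k$ then arrive with the lower packet and leave with the upper one.

\begin{theo}[Classification of tacnodes]\label{thm-class}
\begin{itemize}
\item[(a)] For any data $D$ there is exactly one law $\Prob_D$ of a parabolic Gibbs ensemble with data $D$.
\item[(b)] Let $L$ be any parabolic Gibbs ensemble. Then \eqref{data} holds for some random data $D$, and given $D$ the law of $L$ is $\Prob_D$.
\end{itemize}
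\end{theo}

Theorem \ref{thm-class} is proven in \S\ref{subsec-class} from three lemmas, whose proofs are completed in \S\ref{sec-infinity}. When $D$ has no wanderers and satisfies \eqref{charge}, we call $\Prob_D$ the \emph{$k$-tacnode ensemble} with parabolas $p_\pm$. Thus a parabolic Gibbs ensemble without wanderers is, up to a shift of the index, a mixture of $k$-tacnode ensembles. Affine shifts, time translation, and Brownian scaling reduce the two parabolas to two parameters, their separation and the ratio $q_+/q_-$.

\subsection{Results on nonintersecting bridges}

The solvable example is the following. Let $\mathcal U_k$ be the solution of the coupled Painlev\'e-II system singled out in \cite[\S1.1]{BL}. Its logarithmic derivative is a rescaled generalized Hastings--McLeod function, so $\mathcal U_k$ has no real zeros \cite{CKV}. Let $K^{(k)}$ be the kernel defined in \cite[\S1.2]{BL}, and put $d:=2^{-5/3}\pi$.

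\begin{prop}[{The solvable model \cite[Theorems 1.2 and 1.4]{BL}}]\label{prop-BL}
Fix an integer $k\ge0$ and $s\in\R$. Consider $n$ nonintersecting Brownian bridges on the unit circle, with diffusion parameter $n^{-1/2}$ and drift $\mu=\frac{k\log n}{3\pi n}$, that are at angle $0$ at times $0$ and $T$. Suppose $2^{2/3}\pi^{-2}n^{2/3}(\pi^2-T)\to s$. Then the total winding number $W$ satisfies
\[
\Prob(W=k)\to1,\qquad \Prob(W=k+1)=\frac{ie^{2\pi n\mu}\,\mathcal U_k(s)}{2(2n)^{(2k+1)/3}}\,(1+o(1)).
\]
At times $T/2+d^2n^{-1/3}t$ and angles $-\pi-dn^{-2/3}\xi$, the extended correlation kernel converges to $K^{(k)}_{t,t'}(\xi,\xi';s)$.
\end{prop}

The estimates that prove the last statement in \cite{BL} are uniform for bounded $\xi,\xi'$.

We now describe general boundary data. We use local units throughout, so that the paths are standard Brownian bridges on $[-S_n,T_n]$ with $S_n,T_n\to\infty$. The dependence on $n$ is often suppressed. A \emph{boundary configuration} is a pair $(a,b)$ of nonincreasing sequences indexed by $\Z$, of one of two types.
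\begin{itemize}
\item On the line, $a$ and $b$ are finite on a common finite interval of indices. They equal $+\infty$ before it and $-\infty$ after it.
\item On the circle of circumference $\Lambda$, they satisfy $a_{j+n}=a_j-\Lambda$ and $b_{j+n}=b_j-\Lambda$.
\end{itemize}
Let $X(a,b)$ consist of bridges $X_j$ from $a_j$ to $b_j$, conditioned on $X_j>X_{j+1}$. On the circle we set $X_{j+n}=X_j-\Lambda$, so these are the lifts of $n$ paths with a prescribed total winding. Coinciding endpoints are understood as limits of distinct ones.

Fix a reference configuration $(a^\circ,b^\circ)$ for each $n$. Its \emph{lower packet} $P$ and \emph{upper packet} $P'$ consist of the paths with $j\ge1$ and with $j\le0$. On the circle we take $1\le j\le n$ and $1-n\le j\le0$. Each packet is run \emph{alone on the line}, with no interaction with the other. We assume that the sizes of the packets tend to infinity and that, for each fixed $t$,
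\begin{equation}\label{edge}
P_1(t)\Rightarrow p_-(t)+(2q_-)^{-1/3}\chi,\qquad P'_0(t)\Rightarrow p_+(t)-(2q_+)^{-1/3}\chi.
\end{equation}
This says that the two facing edges have Tracy--Widom fluctuations and touch on the scale of those fluctuations. It involves only one packet and one time. Such limits are classical when all paths of a packet start and end together \cite{TW94}. They are known at regular edges for general starting points and a common endpoint \cite{CP}, and for a class of general starting and ending points \cite{Huang}.

\begin{theo}[Universality]\label{thm-univ}
Assume \eqref{edge}. Let $(a,b)$ be boundary configurations, on the same line or circle, such that for some fixed $m\ge1$ and all $j$,
\begin{equation}\label{interlace}
a^\circ_{j+m}\le a_j\le a^\circ_{j-m},\qquad b^\circ_{j+m}\le b_j\le b^\circ_{j-m}.
\end{equation}
Suppose that $a_j/S_n\to\sg_j^-$ and $b_j/T_n\to\sg_j^+$ in $[-\infty,\infty]$ for each $j$. Then $D=(p_+,p_-,\sg^-,\sg^+)$ are data, and $X(a,b)$ converges in law to $\Prob_D$, uniformly on compact sets of indices and times.
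\end{theo}

Theorem \ref{thm-univ} is proven in \S\ref{subsec-univ}. The slopes always converge along a subsequence, so the theorem identifies every limit of a bounded perturbation. On the line, one obtains the $k$-tacnode ensemble by moving $k$ endpoints from the lower packet to any positions a macroscopic distance above the common tangent. On the circle, one obtains it by taking $a=a^\circ$ and $b_j=b^\circ_{j-k}$, which fixes the total winding to be $k$.

\begin{cor}[The correlation kernel]\label{cor-kernel}
For $k\ge0$, the $k$-tacnode ensemble with $p_\pm(t)=\pm(s+t^2/16)$ is determinantal with kernel $K^{(k)}_{t,t'}(-x,-x';s)$.
\end{cor}

Up to the symmetries above, this covers all cases with $q_+=q_-$ and no wanderers. We do not obtain a formula for the kernel in the other cases.

\subsection{Results on winding numbers}

Take a reference configuration on the circle of circumference $\Lambda$. Keep the points $a_1^\circ,\dots,a_n^\circ$ and $b_1^\circ,\dots,b_n^\circ$, and change the circumference to $\Lambda+2h$. Let $W$ be the total winding of the nonintersecting bridges, without drift, between these two sets of points. We normalize $W$ so that $W=k$ corresponds to $b_j=b^\circ_{j-k}$, and set $\rho_{n,k}(h):=\Prob(W=k+1)/\Prob(W=k)$.

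\begin{theo}[Universality of the Painlev\'e-II functions]\label{thm-wind}
Suppose \eqref{edge} holds with $p_\pm(t)=\pm(s+t^2/16)$. Then for each integer $k\ge0$ and each $h\in\R$,
\[
\lim_{n\to\infty}\frac{\rho_{n,k}(h)}{\rho_{n,k}(0)}=\frac{\mathcal U_k(s+h)}{\mathcal U_k(s)}.
\]
\end{theo}

Theorem \ref{thm-wind} is proven in \S\ref{subsec-wind}. So the odds of one more turn around the circle are given by $\mathcal U_k$, up to a factor that does not depend on the gap. We do not compute that factor.

\subsection{Outline and notation}

In \S\ref{sec-proofs} we deduce the theorems from three lemmas, and \S\ref{sec-setup} collects inequalities for blocks. The main step is \S\ref{sec-barriers}. There we remove the upper half of a parabolic ensemble and show that the lower half rises by only a bounded amount. If it rose by $H$, then log-concavity and total positivity would allow only $O(H)$ curves above the old ceiling. So few curves can reach a height of only $O(H^{2/3})$, which bounds $H$. Proposition \ref{prop-AH} then traps each half between two index shifts of an Airy line ensemble. In \S\ref{sec-infinity} we show that the remaining freedom at infinity has no effect, and we prove the lemmas.

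Several ingredients are borrowed. Monotone comparisons and the tightness argument of \S\ref{subsec-compact} come from \cite{CH}. Comparisons with Airy ensembles of slightly different curvature are used in \cite{AH}. Uniform bounds on increments by way of convexity appear in \cite{Wu}, and rigidity of the Airy line ensemble in \cite{DV}. Lemma \ref{lem-count} is an oscillation argument in the style of \cite{GK}, and its analogue for Hermitian kernels is in \cite{HKPV}. Combining monotonicity with tail triviality to prove uniqueness is familiar from the Ising model \cite{Aiz}.

\medskip\noindent{\it Notation}.
We write $X\preceq_\eta X'$ if the two ensembles can be coupled so that, with probability at least $1-\eta$, $X_j(t)\le X'_j(t)$ for all $j$ and $t$. By Strassen's theorem \cite{Str} this is equivalent to $\Prob(X\in I)\le\Prob(X'\in I)+\eta$ for all increasing events $I$. It is preserved under weak limits. We write $\preceq$ for $\preceq_0$. The \emph{tail} $\sg$-field is the intersection over $R$ of the $\sg$-fields generated by the ensemble outside the box $\{-R,\dots,R\}\times(-R,R)$.

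\section{Proofs of the main theorems assuming results on Gibbs ensembles}\label{sec-proofs}

The following three lemmas are proven in \S\ref{sec-infinity}.

\begin{lem}\label{lem-data}
A tail-trivial parabolic Gibbs ensemble has deterministic data.
\end{lem}

\begin{lem}\label{lem-unique}
Two tail-trivial parabolic Gibbs ensembles with the same data have the same law.
\end{lem}

\begin{lem}\label{lem-finite}
Under the hypotheses of Theorem \ref{thm-univ}, $D$ are data, the ensembles $X=X(a,b)$ are tight, and every subsequential limit is a parabolic Gibbs ensemble with data $D$. Moreover, if $\sg_j^+<\sg<\infty$ and $\eta>0$, there is $K$ such that for all large $n$,
\begin{equation}\label{uniform}
\Prob\big(X_j(t)\le K+\sg t\text{ for }0\le t\le T_n\big)\ge1-\eta.
\end{equation}
The corresponding bounds hold after reflecting time or space.
\end{lem}

\subsection{Proof of Theorem \ref{thm-class} (classification)}\label{subsec-class}

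Conditioned on its tail $\sg$-field, a Gibbs ensemble is almost surely a tail-trivial Gibbs ensemble. This is the standard extremal decomposition \cite{Dyn}. If the ensemble is parabolic, or has data $D$, then so does almost every component. Hence Lemmas \ref{lem-data} and \ref{lem-unique} give part (b) and the uniqueness in part (a).

For existence, let $S_n=T_n=n$ and write $p_-(t)=\ell(t)-q_-t^2/2$ with $\ell$ affine. Let the lower packet have $N=\lfloor q_-^2n^3/2\rfloor$ paths, all starting and ending on the line $\ell-\sqrt{2Nn}$. Then $P_1(t)$ has the law of
\[
\ell(t)-\sqrt{2Nn}+\sqrt{(n^2-t^2)/(2n)}\;\lambda_N,
\]
where $\lambda_N$ is the largest eigenvalue of an $N\times N$ GUE matrix. Since $N^{1/6}(\lambda_N-2\sqrt N)\Rightarrow\chi$ \cite{TW94}, the first half of \eqref{edge} holds. Build the upper packet in the same way.

Keep the same set of indices. Let $a_j$ be the upper starting point if $\sg_j^-=+\infty$, the lower starting point if $\sg_j^-=-\infty$, and $\sg_j^-n$ otherwise. Define $b_j$ likewise from $\sg_j^+$. Then \eqref{interlace} holds for some $m$, and Lemma \ref{lem-finite} produces a parabolic Gibbs ensemble with data $D$. \qed

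\subsection{Proof of Theorem \ref{thm-univ} and Corollary \ref{cor-kernel} (universality)}\label{subsec-univ}

By Lemma \ref{lem-finite} and Theorem \ref{thm-class}(a), the sequence is tight and all its limit points equal $\Prob_D$. This proves the theorem.

For the corollary, take the model of Proposition \ref{prop-BL}, in the local time $t$ and the coordinate $x=(\theta-\pi)n^{2/3}/d$, where $\theta$ is the lifted angle. In these units the diffusion parameter is one. The GUE edge limit gives
\[
P_1(t)\Rightarrow-s-t^2/16+2^{2/3}\chi,
\]
and the symmetric statement for $P'_0$. This is \eqref{edge} with $q_\pm=1/8$.

The drift multiplies the weight of each configuration by a constant times $e^{2\pi n\mu W}$. So given $W=k$ the ensemble is $X(a^\circ,b)$ with $b_j=b^\circ_{j-k}$, and it converges to the $k$-tacnode ensemble by Theorem \ref{thm-univ}. The limiting curves tend to $\pm\infty$ as $j\to\mp\infty$, so the point processes at finitely many times converge too. Finally $\Prob(W=k)\to1$, and $x=-\xi$ modulo the circumference. Proposition \ref{prop-BL} therefore identifies the correlation functions. \qed

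\subsection{Proof of Theorem \ref{thm-wind} (winding numbers)}\label{subsec-wind}

Exchanging the two circumferences if necessary, we may assume $h>0$. By continuity for fixed $n$, we may also assume the endpoints are distinct. Let $Z_k(h)$ be the total Wiener weight of the nonintersecting configurations with $W=k$ and circumference $\Lambda+2h$. Then $\rho_{n,k}(h)=Z_{k+1}(h)/Z_k(h)$.

Put $\phi_j\equiv1$ for $j\le0$ and $\phi_j\equiv0$ for $j>k$. For $1\le j\le k$, let $\phi_j(t)$ equal $0$ for $t\le0$, $t$ for $0\le t\le1$, and $1$ for $t\ge1$. Consider the map $X_j\mapsto X_j-2h\phi_j$, $0\le j\le n$. It is a bijection from the configurations counted by $Z_k(h)$ that lie in
\[
G:=\big\{X_j-X_{j+1}>2h(\phi_j-\phi_{j+1})\text{ at all times, for }j=0\text{ and }j=k\big\}
\]
onto the configurations counted by $Z_k(0)$. The Cameron--Martin formula gives
\begin{equation}\label{CM}
\frac{Z_k(0)}{Z_k(h)}=\E\bigg[\mathbf 1_G\exp\bigg(2h\sum_{j=1}^k\big(X_j(1)-X_j(0)\big)-2kh^2\bigg)\bigg].
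\end{equation}
Here $X$ is the ensemble with winding $k$ and circumference $\Lambda+2h$. By Theorem \ref{thm-univ}, it converges to the $k$-tacnode ensemble with parabolas $p_++2h$ and $p_-$.

We pass to the limit in \eqref{CM}. The increments $X_j(1)-X_j(0)$ are tight, so by Lemma \ref{lem-convex}(b) all their exponential moments are bounded in $n$. By \eqref{uniform} and its reflections, the inequalities defining $G$ hold for $|t|\ge R$ with probability close to one when $R$ is large, uniformly in $n$. In the limit, the Gibbs property makes finitely many curves on $[-R,R]$ absolutely continuous with respect to independent bridges. So the event that the inequalities hold on $[-R,R]$ has a boundary of probability zero. Hence \eqref{CM} converges to the same expectation under the limiting ensemble.

This limit is positive. Indeed, with positive probability the inequalities hold for $|t|\ge R$, while two distant curves are more than $2h+1$ above and below the origin on $[-R,R]$. Resampling the curves between those two then produces $G$ with positive probability.

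It follows that $\rho_{n,k}(h)/\rho_{n,k}(0)$ has a limit depending only on $k$, $s$, and $h$. We evaluate it in the model of Proposition \ref{prop-BL}, where $\Lambda=2\pi n^{2/3}/d$. By Brownian scaling, changing $\Lambda$ to $\Lambda+2h$ has the same effect on $W$ as changing $T$ to $T\Lambda^2/(\Lambda+2h)^2$. This replaces $s$ by $s+h$. Proposition \ref{prop-BL}, with the drift factor removed, now gives the limit $\mathcal U_k(s+h)/\mathcal U_k(s)$. \qed

\section{Setup of the comparison inequalities}\label{sec-setup}

\subsection{Monotonicity, convexity, and total positivity}

\begin{lem}\label{lem-mono}
Let $B_1,\dots,B_m$ be independent Brownian bridges, conditioned on an event of positive probability. Suppose the event is described by the inequalities $B_j\ge B_{j+1}$ on a given set of times, possibly by $B_m\ge B_1-\Lambda$, and by barriers $g_j\le B_j\le f_j$, where $f_j,g_j$ are functions with values in $[-\infty,\infty]$. Then raising any endpoints or barriers raises the law in the order $\preceq$.
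\end{lem}

\begin{proof}
First impose the inequalities at finitely many times only. Let $u$ and $v$ be the densities of the values at those times, before and after raising. The heat kernel is totally positive of order two, so $u(x\wedge y)v(x\vee y)\ge u(x)v(y)$. By Preston's theorem \cite{Pre}, this implies that $v$ dominates $u$. Since paths are continuous, each constraint is determined by countably many times. Let the finite sets increase to a dense set containing all of these. The conditioned laws then converge in total variation.
\end{proof}

We use three consequences.
\begin{itemize}
\item[(M1)] Deleting the ceiling or some top curves of a block raises the other curves. Deleting the floor or some bottom curves lowers them. To see this, condition on the deleted curves.
\item[(M2)] In a block, events of the form $\{X_j\le f_j\text{ for all }j\}$ are positively correlated. Indeed, conditioning on one of them lowers the barriers.
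\item[(M3)] Fix an interval, a compact set $C$ in its interior, numbers $m$ and $M$, and continuous functions $\Phi<V$. There is $c>0$ such that every block of $m$ curves with endpoints below $M$ and floor below $\Phi$ stays below $V$ on $C$ with probability at least $c$. Indeed, all such blocks are dominated by one fixed block.
\end{itemize}

\begin{lem}\label{lem-convex}
Let $X$ be one of finitely many independent Brownian bridges, conditioned on a convex event of positive probability.
\begin{itemize}
\item[(a)] For any continuous $U$, the function $h\mapsto\Prob(X\le U+h)$ is log-concave.
\item[(b)] Put $\bar X=X-\E X$. For any time $t_0$ and any $x,\delta>0$,
\begin{equation}\label{incr}
\Prob\big(|\bar X(t)-\bar X(t_0)|\le x+\delta|t-t_0|\text{ for all }t\big)\ge1-8e^{-\delta x}.
\end{equation}
\end{itemize}
\end{lem}

\begin{proof}
Part (a) is Pr\'ekopa's theorem \cite{Prek}. For (b) we use Harg\'e's inequality \cite{Har}: if $Z$ has a log-concave density with respect to the law of a Gaussian vector $G$, then $\E F(Z-\E Z)\le\E F(G-\E G)$ for convex $F$. By Pr\'ekopa's theorem it applies to the values of $X$ at finitely many times. By Jensen's inequality, the increments of the centered bridge may then be replaced by those of Brownian motion. Take
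\[
F(y)=\exp\Big(\delta\sup_t\big(|y(t)-y(t_0)|-\delta|t-t_0|\big)\Big),
\]
first over finitely many times and then over all times. For Brownian motion the supremum is at most the maximum of four exponential variables of rate $2\delta$. So $\E F\le8$, and Markov's inequality gives \eqref{incr}.
\end{proof}

\begin{lem}\label{lem-count}
Let $X$ be a block with no ceiling. For any interior time $t$, any level $u$, and any index $m$,
\[
\Prob(X_m(t)>u)\;\Prob(X_1(t)\le u)\le2^{-m}.
\]
\end{lem}

\begin{proof}
Let the block have $r$ curves, and assume $u$ is above the floor at time $t$, since otherwise the claim is trivial. By the Karlin--McGregor formula \cite{KM}, the positions at time $t$ have density proportional to $\det[\varphi_i(x_j)]\det[\psi_i(x_j)]$. Here $\varphi_i$ and $\psi_i$ are the continuous transition densities, from the $i$th starting point and to the $i$th endpoint, of Brownian motion killed on the floor. The same formula shows that all ordered minors of both matrices are positive.

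This has two consequences. First, a nonzero real combination of the $\varphi_i$ has at most $r-1$ zeros. Second, a piecewise continuous function with finitely many zeros that is orthogonal to every $\psi_i$ changes sign at least $r$ times. For if it changed sign only at $y_1,\dots,y_l$ with $l<r$, then the determinant of $\psi_1,\dots,\psi_{l+1}$ at $(x,y_1,\dots,y_l)$ would change sign at exactly those points, and could not be orthogonal to it.

Let $N$ be the number of curves above $u$ at time $t$. Let $w$ equal $z$ on $(u,\infty)$ and $1$ elsewhere. Then $\E z^N$ is a constant multiple of $\det[\int\varphi_i\psi_jw]$. Suppose it vanishes at some $z\notin(-\infty,0]$. Then there is a nonzero complex combination $\varphi$ of the $\varphi_i$ such that $\varphi w$ is orthogonal to every $\psi_j$. So for almost every $\theta$, the function $\operatorname{Re}(e^{i\theta}\varphi w)$ changes sign at least $r$ times.

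Let $n_-(\theta)$ and $n_+(\theta)$ count the zeros of $\operatorname{Re}(e^{i\theta}\varphi)$ below and above $u$. The number of sign changes is at most $n_-(\theta)+n_+(\theta+\arg z)$, plus one if there is a sign change at $u$. Average over $\theta$. If $\varphi(u)=0$, then $n_-+n_+\le r-2$, and the average is at most $r-1$. If $\varphi(u)\ne0$, then a sign change at $u$ occurs for a fraction $|\arg z|/\pi<1$ of the angles, and the average is less than $r$. Both cases are contradictions.

So all zeros of $\E z^N$ lie in $(-\infty,0]$. Hence $N$ has the law of a sum of independent Bernoulli variables, with some parameters $\pi_i$. Then $\E2^N\cdot\Prob(N=0)=\prod_i(1-\pi_i^2)\le1$, and Markov's inequality finishes the proof.
\end{proof}

\subsection{Blocks above a concave floor}

\begin{lem}\label{lem-tent}
Fix $m$ and $\eta>0$. There is $K$ such that the following hold for every block $X$ of $m$ curves on $[-S,T]$.
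\begin{itemize}
\item[(a)] If $S,T\ge1$ and the floor and endpoints lie below $-2|t|$, then
\[
\Prob\big(X_1(t)\le K-|t|\text{ for all }t\big)\ge1-\eta.
\]
\item[(b)] If $S=\ep^{-2}\le T$ and the floor and endpoints lie below an affine function $\ell$, then
\[
\Prob\big(X_1(t)\le\ell(t)+K/\ep+\ep t\text{ for }0\le t\le T\big)\ge1-\eta.
\]
\item[(c)] Fix $K_0$ and continuous functions $\Phi<V$ on $\R$, with $V$ bounded below. There is $c>0$ such that the following holds for all large $S$ and $T$. If the floor lies below $\Phi$, and the floor and endpoints lie below $K_0-2|t|$, then $\Prob(X_1\le V)\ge c$.
\end{itemize}
\end{lem}

\begin{proof}
(a) We first show that a single curve with floor and endpoints below $-A|t|$ stays below $K-A'|t|$ with high probability, whenever $0<A'<A$. By Lemma \ref{lem-mono} we may delete the ceiling, take the floor to be $-A|t|$, and put the endpoints one unit above it. By the Cameron--Martin formula, $W(t)=X(t)+A|t|$ is then a bridge from $1$ to $1$, conditioned to be positive and weighted by $e^{-2AW(0)}$. The density of $W(0)$ is proportional to
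\[
\sinh(x/S)\,e^{-x^2/(2S)}\,\sinh(x/T)\,e^{-x^2/(2T)}\,e^{-2Ax}.
\]
For $S\ge1$ the function $x^{-1}\sinh(x/S)e^{-x^2/(2S)}$ is decreasing. So $W(0)$ is dominated by a variable with density proportional to $x^2e^{-2Ax}$.

Given $W(0)$, each half of $W$ is a three-dimensional Bessel bridge. It is therefore bounded by $\max(W(0),1)$ plus the norm of a three-dimensional Brownian bridge from $0$ to $0$. The supremum of that norm minus $(A-A')|t|$ is tight, uniformly in the length of the bridge. This proves the claim for one curve.

For $m$ curves, use (M1) to apply the claim to the bottom curve. Condition on that curve and continue upward, lowering the slope by $1/m$ at each step.

(b) For $t\ge-\ep^{-2}$ we have $\ell(t)\le\ell(t)+4/\ep+2\ep t-2\ep|t|$. Subtract the affine part, rescale by $X\mapsto\ep X(\cdot/\ep^2)$, and apply (a).

(c) By (a), there is $K_1$ such that $X_1\le K_1-|t|$ with probability at least $1/2$. Choose $R$ with $K_1-|t|<V(t)$ for $|t|\ge R$. Resample on $[-R-1,R+1]$. By (M3), the probability that $X_1\le V$ on $[-R,R]$ is bounded below. Combine the two events by (M2).
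\end{proof}

\begin{lem}\label{lem-airy}
Let $p''=-q<0$ and $\eta>0$. Put $\xi_j(t):=A_j^p(t)-p(t)+\gamma_j(q)$, so that the sequence $(\xi_j)$ is stationary in $t$.
\begin{itemize}
\item[(a)] Almost surely $\sup_{|t|\le1}|\xi_j(t)|\to0$ as $j\to\infty$. Also, there is $K$, independent of $j$, such that $\Prob(|\xi_j(t)|\le K+|t|\text{ for all }t)\ge1-\eta$.
\item[(b)] Let $0<q'<q$. There is $K$, independent of $m$, such that every block of $m$ curves with floor and endpoints below $-qt^2/2$ satisfies
\[
\Prob\big(X_1(t)\le Km^{2/3}-q't^2/2\text{ for all }t\big)\ge1-\eta.
\]
\end{itemize}
\end{lem}

\begin{proof}
(a) The number of points $\mathcal A_j(0)$ above $-x$ is a sum of independent Bernoulli variables \cite{HKPV}. As $x\to\infty$, its mean is $\frac2{3\pi}x^{3/2}+O(1)$ and its variance is $O(\log x)$ \cite{Sos}. For fixed $\ep>0$, Bernstein's inequality gives $\Prob(|\xi_j(0)|>\ep)\le Ce^{-cj^{1/3}}$.

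The ensemble $A^p$ is a limit of nonintersecting bridges \cite{CH}, so the increments of $\xi_j$ satisfy \eqref{incr}. Taking $\delta=1$ gives the second claim. For the first, apply \eqref{incr} with $x=\ep$ and $\delta=\sqrt j$ at the points of a grid of mesh $1/j$, and use the Borel--Cantelli lemma.

(b) Choose $q''\in(q',q)$, and let $A$ be the Airy ensemble with parabola $-q''t^2/2$. By (a) there is $K_1$ such that, with probability close to one,
\[
A_{m+1}(t)+K_1m^{2/3}\ge-qt^2/2\quad\text{and}\quad A_1(t)\le K_1-q't^2/2\qquad\text{for all }t.
\]
Condition on $A_{m+1}$ and on the endpoints of $A_1,\dots,A_m$. When the first inequality holds, Lemma \ref{lem-mono} shows that $(A_j+K_1m^{2/3})_{j\le m}$ dominates $X$. The second inequality gives the bound.
\end{proof}

\subsection{Compactness}\label{subsec-compact}

\begin{lem}\label{lem-compact}
Let $X^n$ be ensembles indexed by $\N$ or $\Z$ that have the Gibbs property in each fixed box once $n$ is large. Suppose $\sup_{|t|\le R}|X_j^n(t)|$ is tight for all $j$ and $R$. If the index set is $\Z$, suppose also that for all $R$ and $\eta$ there is $J$ with
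\[
\liminf_n\Prob\big(X^n_{-J}\ge2\text{ and }X^n_J\le-2\text{ on }[-R,R]\big)\ge1-\eta.
\]
Then $(X^n)$ is tight, and every subsequential limit is a Gibbs ensemble.
\end{lem}

\begin{proof}
Fix $R$ and finitely many indices, and consider a block on $[-R-1,R+1]$ containing those indices. If it contains enough curves, then outside an event of small probability its endpoints lie in a fixed interval $[-M,M]$, its floor lies below $y-2$, and its ceiling lies above $y+2$. Here $y$ is a constant. For $\Z$ we take $y=0$. For $\N$ the block includes the top curve and we take $y$ large.

Condition on such boundary data. Let $\Q$ be the law of the bridges when the avoidance constraints are imposed only for $R\le|t|\le R+1$. The block has law $\Q(\,\cdot\mid E)$, where $E$ is avoidance on $[-R,R]$. We claim that $\Q(E)\ge c$ for a constant $c>0$.

Choose disjoint ordered intervals $[l_j,u_j]$ inside $(y-1,y+1)$. Let $E^+$ be the event that $X_j\le u_j$ on $[-R,R]$ for all $j$, and $E^-$ the event that $X_j\ge l_j$ there for all $j$. Then $E^+\cap E^-\subset E$. By Lemma \ref{lem-mono}, $\Q(E^+)$ only decreases if we raise the endpoints to fixed values, raise the floor to $y-2$, and delete the ceiling. Likewise $\Q(E^-\mid E^+)$ only decreases if we lower the endpoints to fixed values, lower the ceiling to $y+2$, and delete the floor. Both resulting probabilities are positive constants, which proves the claim.

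So the law of the block is at most $\Q/c$. Under $\Q$, the curves on $[-R,R]$ are independent bridges given their values at $\pm R$. This gives tightness.

Write one such bridge as $\zeta\phi$ plus an independent process, where $\zeta$ is Gaussian and $\phi=1$ on $[-R/2,R/2]$. It follows that under $\Q$, the minimum over $[-R/2,R/2]$ of the difference of two curves has a bounded density. Hence the limiting curves are strictly ordered. The law of a block is continuous in strictly ordered boundary data, so the Gibbs property passes to the limit.
\end{proof}

\section{Construction of the Airy barriers}\label{sec-barriers}

This section proves the following statement about one half of an ensemble.

\begin{prop}\label{prop-barrier}
Let $L$ be a tail-trivial Gibbs ensemble indexed by $\Z$. Suppose that for some $r\ge1$ and $q>0$, almost surely $L_0(t)/|t|\to+\infty$ and $L_r(t)/t^2\to-q/2$ as $|t|\to\infty$. Then there is a deterministic quadratic $p$ with $p''=-q$ such that
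\begin{equation}\label{barrier}
(L_{r-1+j})_{j\ge1}\preceq A^p\qquad\text{and}\qquad(A^p_{m+j})_{j\ge1}\preceq_\eta(L_j)_{j\ge1},
\end{equation}
where the second relation holds for each $\eta>0$ with some $m=m(\eta)$.
\end{prop}

\subsection{Removal of the ceiling}

For an integer $R>r$, let $\Prob_R$ be the conditional law of $L$ given the configuration outside $\{-R,\dots,R\}\times(-R,R)$. By backward martingale convergence and tail triviality, for each event $E$ we have almost surely
\begin{equation}\label{mart}
\Prob_R(E)\to\Prob(E).
\end{equation}
Fix an outcome $\omega$ for which $\Prob_R$ converges weakly to $\Prob$, and for which \eqref{mart} holds for each event used below. Countably many events suffice, since all constants can be taken rational. From now on the boundary data are deterministic.

Starting from $(L_r,L_{r+1},\dots)(\omega)$, resample $L_r,\dots,L_R$ on $[-R,R]$ as the block with floor $L_{R+1}$ and \emph{no ceiling}. Call the resulting curves $Y_1,Y_2,\dots$, and call their law $\Q_R$. Bounds on curves under $\Q_R$ are meant on $[-R,R]$.

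We use two comparisons. By (M1),
\begin{equation}\label{comp1}
(L_{r-1+j})_{j\ge1}\text{ under }\Prob_R\quad\preceq\quad Y\text{ under }\Q_R.
\end{equation}
Next let $m\ge0$ and $c\ge0$, and let $U$ be a function with $\Prob_R(L_0\ge U)>0$. Give the curves $(Y_{m+j})_{j\ge1}$ a ceiling $f\le U+c$, by conditioning on $Y_m=f$ if $m\ge1$, and on $Y_1\le f$ if $m=0$. Then
\begin{equation}\label{comp2}
(Y_{m+j})_{j\ge1}\quad\preceq\quad(L_j+c)_{j\ge1}\text{ under }\Prob_R(\,\cdot\mid L_0\ge U).
\end{equation}
Indeed, outside the box $Y_{m+j}$ equals $L_{r-1+m+j}$, which lies below $L_j$. On the right, condition on $L_0$ and on the surplus curves at the bottom. Then both sides are blocks of the same size, and the left one has lower endpoints, floor, and ceiling.

\subsection{The cost of a ceiling}

\begin{lem}\label{lem-cost}
There are a bounded continuous function $U$ and a constant $F$ such that, for all large $R$, the function $g_R(h):=\Q_R(Y_1\le U+h)$ satisfies
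\[
g_R(h)\le e^{Fh}g_R(0)\qquad\text{for all }h\ge0.
\]
\end{lem}

\begin{proof}
Almost surely there are a rational $\delta>0$, an integer $K_0$, and a compactly supported piecewise linear $U$ with rational nodes and values, such that
\[
L_0\ge U\qquad\text{and}\qquad L_r\le\Phi:=\min(U-2\delta,\,K_0-2|t|).
\]
There are countably many choices, so for one of them this event $E_0$ has positive probability. For large $R$ we have $\Prob_R(E_0)\ge\Prob(E_0)/2$. In particular, the floor and endpoints of $Y$ lie below $\Phi$, and $g_R(0)>0$.

By \eqref{comp2} with $m=c=0$,
\[
\Q_R(Y_r\le\Phi\mid Y_1\le U)\ge\Prob(E_0)/2.
\]
Given $Y_r\le\Phi$, Lemma \ref{lem-tent}(c) shows that the top $r-1$ curves stay below $U-\delta$ with probability bounded below. Hence $g_R(-\delta)\ge c_0g_R(0)$, with $c_0>0$ independent of $R$. Since $g_R$ is log-concave by Lemma \ref{lem-convex}(a), the claim holds with $F=\delta^{-1}\log(1/c_0)$.
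\end{proof}

\subsection{The bound on the top curve}

Put $u:=\sup|U|$.

\begin{lem}\label{lem-top}
Let $0<q'<q$ and $\eta\in(0,1/5)$. There is $K$ such that the following holds for all large $R$ and all $m\ge1$. If $\Q_R(Y_m(t)>u)\le\eta$ for every $t\in[-R,R]$, then
\[
\Q_R\big(Y_1(t)\le Km^{2/3}-q't^2/2\text{ for all }|t|\le R\big)\ge1-4\eta.
\]
\end{lem}

\begin{proof}
Let $t_*$ maximize $\E Y_m(t)-|t|/2$ on $[-R,R]$. Apply \eqref{incr} at $t_*$ with $\delta=1/2$. There is $K_1=K_1(\eta)$ such that, with probability at least $1-2\eta$,
\[
Y_m(t)\le Y_m(t_*)+\frac{|t|-|t_*|}2+K_1+\frac{|t-t_*|}2\le u+K_1+|t|\qquad\text{for all }|t|\le R.
\]
Choose $q''\in(q',q)$. By hypothesis and \eqref{mart}, there is $K_2>0$ such that for large $R$,
\[
\Prob_R\big(L_0(t)\ge|t|-K_2\text{ and }L_r(t)\le K_2-q''t^2/2\text{ for all }t\big)\ge1-\eta.
\]
Apply \eqref{comp2} with the function $|t|-K_2$ in place of $U$ and with $c=u+K_1+K_2$. With probability at least $1-3\eta$ we get $Y_{m+r}(t)\le c+K_2-q''t^2/2$.

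The endpoints of $Y$ and its deterministic floor lie below the same parabola, because the event in the last display has positive $\Prob_R$-probability. So Lemma \ref{lem-airy}(b) applies to the resampled curves among $Y_1,\dots,Y_{m+r-1}$, and gives the result.
\end{proof}

\begin{lem}\label{lem-released}
For all $0<q'<q$ and $\eta>0$ there is $K$ such that, for all large $R$,
\[
\Q_R\big(Y_1(t)\le K-q't^2/2\text{ for all }|t|\le R\big)\ge1-\eta.
\]
\end{lem}

\begin{proof}
Let $H=H_R$ be the least $h\ge0$ with $g_R(h)\ge1/2$. Lemma \ref{lem-cost} gives $g_R(0)\ge\frac12e^{-FH}$. Since $\Q_R(Y_1(t)\le u)\ge g_R(0)$, Lemma \ref{lem-count} gives
\begin{equation}\label{count}
\Q_R(Y_m(t)>u)\le2^{1-m}e^{FH}\qquad\text{for all }m\ge1\text{ and }|t|\le R.
\end{equation}
For endpoints and for curves that are not resampled, the left side is zero.

Take $m=\lceil2FH\rceil+5$. The right side of \eqref{count} is then less than $1/10$. By Lemma \ref{lem-top}, $Y_1\le Km^{2/3}$ with probability at least $3/5$. By the definition of $H$,
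\[
H\le u+K(2FH+6)^{2/3}.
\]
Hence $H_R$ is bounded as $R\to\infty$. So for a fixed large $m$ the right side of \eqref{count} is as small as we please, and a second use of Lemma \ref{lem-top} completes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{prop-barrier}}

Lemma \ref{lem-released} bounds the curves of $Y$ from above, and \eqref{comp1} bounds them from below. By Lemma \ref{lem-compact}, $\Q_R$ converges along a subsequence to a Gibbs ensemble $Y^\infty$ indexed by $\N$. The same two bounds show that $Y^\infty_1$ satisfies the hypothesis of Proposition \ref{prop-AH}. So $Y^\infty$ has the law of $A^p$, where $p''=-q$ and the affine part of $p$ may be random. Passing to the limit in \eqref{comp1} gives the first relation in \eqref{barrier}.

For the second, choose $K$ with $\Prob(L_0\ge-K)>1-\eta/2$. There is $m$ such that $\Q_R(Y_m\le-K)\ge1-\eta/2$ for all large $R$ in the subsequence. Outside a compact time interval this follows from Lemma \ref{lem-released}. On that interval it follows from weak convergence and Lemma \ref{lem-airy}(a). By \eqref{comp2} with $c=0$ and $U=-K$, every increasing event $I$ satisfies
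\[
\Q_R\big((Y_{m+j})_{j\ge1}\in I\big)\le\frac\eta2+\Prob_R\big((L_j)_{j\ge1}\in I\mid L_0\ge-K\big)\le\eta+\Prob_R\big((L_j)_{j\ge1}\in I\big).
\]
The second relation follows in the limit.

It remains to see that $p$ is deterministic. For fixed $t$, the upper and lower limits of $L_j(t)+\gamma_j(q)$ as $j\to\infty$ are tail measurable. So they are constants $\lambda^*\ge\lambda_*$ in $[-\infty,\infty]$. We have $A^p_j(t)+\gamma_j(q)\to p(t)$ and $\gamma_{j+m}-\gamma_j\to0$. The first relation therefore gives $\lambda^*\le p(t)$ almost surely. The second gives $p(t)\le\lambda_*$ with probability at least $1-\eta$, for every $\eta$. Hence $p(t)$ is constant. \qed

\section{Analysis at infinity and proofs of the lemmas}\label{sec-infinity}

\subsection{Proof of Lemma \ref{lem-data}}

Let $L$ be tail-trivial and parabolic. The indices and curvatures in \eqref{parabolic} can then be chosen deterministic. Call the indices $i_0<j_0$. Apply Proposition \ref{prop-barrier} to $(L_{i_0+j})_j$ and to $(-L_{j_0-j})_j$. This gives deterministic parabolas $p_-$ and $p_+$.

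For large $j>0$ put $z_j:=p_--\gamma_j(q_-)$ and $z_{-j}:=p_++\gamma_j(q_+)$. By \eqref{barrier}, Lemma \ref{lem-airy}(a), and stationarity, for all $\ep,\eta>0$ there is $J_0$ such that
\begin{equation}\label{rigid}
\Prob\big(|L_j(t)-z_j(t)|\le\ep\text{ for all }|j|>J_0\text{ and }|t-t_0|\le1\big)\ge1-\eta\qquad\text{for every }t_0\in\R.
\end{equation}
This implies the last two limits in \eqref{data}.

We turn to the slopes, and by symmetry we treat only $t\to+\infty$. The slope is $+\infty$ for $j\le i_0$ and $-\infty$ for $j\ge j_0$. Let $i_0<j<j_0$, and let $\sg$ be a rational number above the constant $\liminf L_j(R)/R$, taken along integers $R$. Fix an outcome as in \eqref{mart}, and consider the infinitely many $R$ for which $L_j(R)\le\sg R$.

Under $\Prob_R$, look at the curves $j,\dots,j_0-1$ on $[-\ep^{-2},R]$. If $K$ is large, then with probability close to one their floor $L_{j_0}$ and their endpoints lie below $K+\sg t$. By Lemma \ref{lem-tent}(b), with probability close to one we have $L_j(t)\le K'+(\sg+\ep)t$ on $[0,R]$, where $K'$ does not depend on $R$. Letting $R\to\infty$ shows that $\limsup_{t\to\infty}L_j(t)/t\le\sg+\ep$ almost surely. So the limit exists, and it is constant by tail triviality. \qed

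\subsection{Proof of Lemma \ref{lem-unique}}

Let $L$ be tail-trivial and parabolic with data $D$. Extend the definition of $z_j$ to every index, at times $t\ne0$, by
\[
z_j(t):=\begin{cases}p_+(t)+\gamma_{|j|}(q_+),&\sg=+\infty,\\ \sg|t|,&\sg\text{ finite},\\ p_-(t)-\gamma_{|j|}(q_-),&\sg=-\infty,\end{cases}
\]
where $\sg=\sg_j^\pm$ for $\pm t>0$. These functions depend only on $D$. We first show that for each fixed $j$,
\begin{equation}\label{energy}
\liminf_{|t|\to\infty}\Prob\big(L_j(t)\le z_j(t)\big)>0.
\end{equation}
By symmetry let $t\to+\infty$. There are three cases.

\smallskip\noindent{\it Case 1: $\sg_j^+=-\infty$.}
We claim that $L_j(t)-p_-(t)$ is bounded above in probability as $t\to\infty$. Let $\ell_t$ be the tangent line to $p_-$ at $t$. By \eqref{barrier}, Lemma \ref{lem-airy}(a), and stationarity, there is $K$ independent of $t$ such that, with probability close to one,
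\[
L_{j_0}(v)\le\ell_t(v)+K-2|v-t|\qquad\text{for all }v.
\]
This proves the claim for $j\ge j_0$. For $j<j_0$, consider the curves $j,\dots,j_0-1$ on $[0,S]$. Their left endpoints lie below the same tent with high probability when $t$ is large, because $\ell_t(0)$ grows like $t^2$. Their right endpoints do so when $S$ is large, because $\sg_j^+=-\infty$. The claim follows from Lemma \ref{lem-tent}(a).

By \eqref{rigid} there is a fixed $j'\ge j$ such that $L_{j'+1}\le z_j-1$ on $[t-1,t+1]$ with high probability. Resample the curves $j,\dots,j'$ on this interval, after subtracting $\ell_t$. The function $z_j-\ell_t$ is a time translate of a fixed parabola, and the endpoints are bounded above in probability. So (M3) gives \eqref{energy}.

\smallskip\noindent{\it Case 2: $\sg_j^+=+\infty$.}
By \eqref{rigid} and the ordering of the curves, $L_j(t)-p_+(t)$ is bounded above in probability. Let $j'$ be the last index with $\sg^+_{j'}=+\infty$. Then $L_{j'+1}$ is bounded above by a linear function at large times. So it lies below $z_j-1$ on $[t-1,t+1]$ with probability tending to one. Conclude by (M3) as in Case 1.

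\smallskip\noindent{\it Case 3: $\sg_j^+=\sg$ is finite.}
Let $j'$ be the last index with this slope, and consider the curves $j,\dots,j'$ on $[0,S]$. Take $K$ large, and take $S$ large depending on $t$. With high probability their floor and endpoints lie below the line $v\mapsto K+(\sg+1/t)v$. Apply Lemma \ref{lem-tent}(b) with the origin of time at $t$ and with $\ep=t^{-1/2}$. It shows that $(L_j(t)-\sg t)/\sqrt t$ is bounded above in probability.

The floor $L_{j'+1}$ has a smaller slope. So with probability tending to one it lies below $\sg v-\sqrt t$ for $t/2\le v\le3t/2$. Subtract $\sg v$, rescale this interval to unit length, and apply (M3). This completes the proof of \eqref{energy}.

\smallskip
By \eqref{mart}, the positive correlation in (M2) passes from blocks to $L$. Fix $\ep>0$. Use \eqref{rigid} for the indices $|j|>J_0$, and \eqref{energy} for the finitely many others. We obtain $c>0$ such that, for all large $R$,
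\[
\Prob\big(L_j(\pm R)\le z_j(\pm R)+\ep\text{ for all }j\big)\ge c.
\]
Now let $L'$ be a second tail-trivial parabolic Gibbs ensemble with data $D$. By reflection, and after decreasing $c$,
\[
\Prob\big(L'_j(\pm R)\ge z_j(\pm R)-\ep\text{ for all }j\big)\ge c.
\]
By \eqref{rigid} we can choose $J=J(R)$, increasing to infinity, such that with probability at least $1-c/2$ the curves with indices $\pm(J+1)$ of each ensemble stay within $\ep$ of $z_{\pm(J+1)}$ on $[-R,R]$. Consider the box $\{-J,\dots,J\}\times(-R,R)$. With probability at least $c/2$, all boundary data of $L$ for this box lie below $z+\ep$. With probability at least $c/2$, all those of $L'$ lie above $z-\ep$.

Let $f$ be a bounded, continuous, increasing function of finitely many values of the curves. By tail triviality, the conditional expectation of $f(L)$ given the outside of the box converges to $\E f(L)$ in probability. The same holds for $f(L'+2\ep)$. So within the two events above we can choose boundary data for which these conditional expectations are within $o(1)$ of their means. Lemma \ref{lem-mono} compares the two resulting blocks, and letting $R\to\infty$ gives
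\[
\E f(L)\le\E f(L'+2\ep).
\]
Let $\ep\to0$, and then exchange $L$ and $L'$. Such functions $f$ determine the law, so the two laws agree. \qed

\subsection{Proof of Lemma \ref{lem-finite}}

We may assume that all endpoints are distinct. To arrange this, replace each endpoint $x_j$ of all four sequences by $(1-\ep_n)x_j-\ep_nj\Lambda/n$, with $\Lambda/n$ read as $1$ on the line. This preserves \eqref{interlace} and periodicity, and it changes no limit if $\ep_n\to0$ fast enough.

\smallskip\noindent{\it Step 1: a global bound for one packet.}
We show that for all $A,\eta>0$ there is $K$ such that, for large $n$,
\begin{equation}\label{global}
\Prob\big(P_1(t)\le K-A|t|\text{ on }[-S_n,T_n]\big)\ge1-\eta.
\end{equation}
The function $M(t)=\E P_1(t)-\E P_1(0)$ is concave, since between any two times $P_1$ dominates a free bridge. By \eqref{edge} and \eqref{incr}, there is $C$ with $\limsup_n|M(t)-p_-(t)|\le C(1+|t|)$ for every $t$. So for a large fixed $t_0$ we have $M(\pm t_0)\le-(A+1)t_0$ when $n$ is large. By concavity, $M(t)\le K_1-(A+1)|t|$ everywhere, with $K_1$ independent of $n$. Now \eqref{incr} gives \eqref{global}.

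In particular $a_1^\circ/S_n\to-\infty$ and $b_1^\circ/T_n\to-\infty$. Together with the reflected statements and \eqref{interlace}, this shows that $\sg_j^\pm=-\infty$ for $j>m$ and $\sg_j^\pm=+\infty$ for $j\le-m$. So $D$ are data.

\smallskip\noindent{\it Step 2: convergence of one packet.}
We show that $P\Rightarrow A^{p_-}$. The first task is a lower bound on $P_j$ for fixed $j\ge2$.

Fix $t_0$, and let $\ell$ be the chord of $p_-$ over $[t_0-T,t_0+T]$, raised by a large constant $K$. By \eqref{edge}, with high probability the points $P_1(t_0\pm T)$ lie below $\ell$. Suppose $P_j\le\ell$ on the whole interval as well. Then Lemma \ref{lem-tent}(b) shows that, with conditional probability at least $1/2$,
\[
P_1(t_0)\le p_-(t_0)-q_-T^2/2+K+K'\sqrt T.
\]
For large $T$ this has small probability by \eqref{edge}. So with high probability $P_j$ exceeds $\ell$ somewhere on the interval. By \eqref{incr}, $P_j$ is then bounded below, with high probability, at the deterministic time in the interval where $\E P_j$ is largest.

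Choose one such interval on each side of $[-R,R]$. Between the two resulting times, delete the floor of the top $j$ curves. By (M1) and Lemma \ref{lem-mono}, $\inf_{|t|\le R}P_j(t)$ is bounded below in probability. With \eqref{global}, Lemma \ref{lem-compact} now applies. By Proposition \ref{prop-AH}, each limit is $A^{p_-}$ plus an independent affine function. This function vanishes, since by \eqref{edge} it does not change the law of the top curve at any time. In the same way, $P'$ converges to a reflected Airy ensemble with parabola $p_+$.

\smallskip\noindent{\it Step 3: the reference ensemble.}
The ensemble $X^\circ=X(a^\circ,b^\circ)$ is the pair of packets conditioned on $P_1<P'_0$. On the line the packets are independent, and on the circle $P'$ is the translate of $P$ by $\Lambda$. We claim that the conditioning event has probability at least some $c>0$ for large $n$.

By Steps 1 and 2 there is a fixed $r$ such that, with probability at least $1/2$,
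\[
P_{r+1}(t)\le-1-2|t|\quad\text{and}\quad P'_{-r}(t)\ge1+2|t|\qquad\text{for all }t.
\]
Condition on all curves other than the top $r$ of $P$ and the bottom $r$ of $P'$. These two groups are then independent blocks, on the circle as well as on the line. By Lemma \ref{lem-tent}(c), the first stays below $-1/2$ and the second above $1/2$ with probability bounded below. This proves the claim.

Consequently the law of $X^\circ$ is at most $1/c$ times that of the packets. So $X^\circ$ is tight, and $X_1^\circ$ satisfies \eqref{global}. In any subsequential limit $L^\circ$, the law of each half is absolutely continuous with respect to that of the corresponding Airy ensemble.

\smallskip\noindent{\it Step 4: the perturbed ensemble.}
By \eqref{interlace} and Lemma \ref{lem-mono},
\begin{equation}\label{sandwich}
(X^\circ_{j+m})_j\preceq X\preceq(X^\circ_{j-m})_j.
\end{equation}
On the line we also use (M1) for the indices that occur on only one side. On the circle, all three systems consist of $n$ bridges subject to the same cyclic constraint.

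So Lemma \ref{lem-compact} applies to $X$, and any subsequential limit $L$ is a Gibbs ensemble satisfying \eqref{sandwich} with $L^\circ$ in place of $X^\circ$. By Step 3 and Lemma \ref{lem-airy}(a), $L$ is parabolic and satisfies the last two limits in \eqref{data}.

It remains to prove \eqref{uniform}. For $j>m$ it follows from \eqref{sandwich} and \eqref{global}. For $j\le m$, choose $\ep>0$ with $\sg-\ep>\sg_j^+$, and consider the curves $j,\dots,m$ on $[-\ep^{-2},T_n]$. Their floor $X_{m+1}$ is dominated by $X_1^\circ$, their left endpoints are tight, and their right endpoints are at most $(\sg-\ep)T_n$ for large $n$. So with high probability all of these lie below $K+(\sg-\ep)t$. Lemma \ref{lem-tent}(b) then gives \eqref{uniform}. The reflected bounds are proven in the same way. Together they pass to $L$ and give the first limit in \eqref{data}. \qed

\end{document}
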